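\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathbb H}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
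\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title{Hyperbolic homology spheres with a fixed trace field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many pairwise incommensurable hyperbolic integral homology $3$-spheres with the same trace field, which answers a question attributed to Cooper. More generally, there is one number field for which every finitely generated abelian group is the first homology of infinitely many closed hyperbolic $3$-manifolds with that invariant trace field. The examples contain embedded totally geodesic surfaces. The proof combines the rigidity of triangle groups, Thurston's hyperbolization theorem and a surgery argument in covers with alternating monodromy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $M=\HH^3/\Gamma$ be a closed oriented hyperbolic $3$-manifold and let $\Gamma^{(2)}$ be the subgroup of $\Gamma\subset\PSL_2(\C)$ generated by the squares. The traces of the elements of $\Gamma^{(2)}$ generate a number field $k(M)$, the \emph{invariant trace field} of $M$. The $k(M)$-span of $\Gamma^{(2)}$ in $M_2(\C)$ is the \emph{invariant quaternion algebra}. Neither changes when $M$ is replaced by a finite cover (see \cite[Chapter 3]{MR}). We say that $M$ is a \emph{homology sphere} if $H_1(M;\Z)=0$. In that case $\Gamma^{(2)}=\Gamma$, and $k(M)$ is the ordinary trace field.

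\subsection{Homology and the degree of the trace field}
A question usually attributed to Cooper asks whether infinitely many hyperbolic homology spheres can have trace fields of bounded degree. We show that they can, and that the same holds for any prescribed homology.

\begin{bigthm}\label{ThmA}
There exist a number field $k$ and a quaternion algebra $\cA$ over $k$ with the following property. For every finitely generated abelian group $H$, there are infinitely many pairwise incommensurable closed oriented hyperbolic $3$-manifolds $M$ such that
\begin{enumerate}
\item $H_1(M;\Z)\simeq H$;
\item the invariant trace field of $M$ is $k$ and its invariant quaternion algebra is $\cA$.
\end{enumerate}
In particular, infinitely many pairwise incommensurable hyperbolic homology spheres have trace field $k$.
\end{bigthm}

The usual source of homology spheres, Dehn surgery on a fixed knot, cannot give such a family. Hodgson proved that only finitely many fillings of a one-cusped manifold have a trace field of a given degree (see Long and Reid \cite{LR}), and Jeon extended this to all manifolds of bounded volume \cite{Jeon}. For arithmetic manifolds, there are finiteness theorems when the genus of a fiber is fixed \cite{BMR,CLM} and when the rank is bounded \cite{Zev}.

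In the other direction, the towers of covers of Calegari and Dunfield \cite{CalD} and of Boston and Ellenberg \cite{BE} give infinitely many \emph{rational} homology spheres with the same invariant trace field. Chesebro and DeBlois \cite{CD} obtained infinitely many incommensurable link complements with the same trace field, by stacking copies of a tangle with totally geodesic boundary. We also stack pieces with totally geodesic boundary, and we separate commensurability classes by a version of their Bloch invariant argument. The difficulty is to close up the stack without creating any homology.

\subsection{Totally geodesic surfaces}
To carry this out we need a homology sphere that contains an embedded totally geodesic surface. DeBlois \cite{DeB} constructed rational homology spheres with this property. To our knowledge, the integral case was open.

\begin{bigthm}\label{ThmB}
There is a closed hyperbolic surface $F$ of genus $14$ such that, for every $j\geq 1$, some hyperbolic homology sphere contains $j$ disjoint embedded totally geodesic copies of $F$.
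\end{bigthm}

The surface $F$ is a cover of degree $n=1092$ of the sphere $T$ with three cone points of orders $2,3,7$. Each of our pieces covers a $3$-orbifold bounded by copies of $T$. Since $T$ has only one hyperbolic structure, we can change the interior of these orbifolds and the geodesic boundaries will still match.

\subsection{Surgery in an irregular cover}
The price of this rigidity is that a surgery in the orbifold produces $n$ simultaneous surgeries in the cover. Cooper and Long \cite{CL} used lifted surgeries to kill the rational homology of a regular cover. To control the integral homology, we first enlarge the monodromy group to the alternating group $\Alt_n$. The image of $\Z[\Alt_n]$ in $M_n(\Z)$ contains idempotents of rank one, and these allow us to cancel the homological effect of all but two of the $2n$ lifts of a two-component link (Proposition \ref{PropSimulation}). A parity condition remains. We meet it by taking a connected sum with the Poincar\'e sphere.

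The field $k$ is not explicit. We do not claim that our manifolds have integral traces, and the construction says nothing about the number of arithmetic homology spheres.

\subsection{Plan of the paper}
The proof has three parts. In the first (\S\ref{SecBlocks} and \S\ref{SecHyp}) we define the pieces, called blocks, and we use results of Myers to make them hyperbolic without changing the homology. In the second (\S\ref{SecSurgery} and \S\ref{SecHomology}) we prove the surgery statement and construct finitely many blocks from which every first homology group can be obtained. In the third (\S\ref{SecFields} and \S\ref{SecProof}) we compute the trace fields and prove the two theorems.

Manifolds and orbifolds are smooth and oriented, and homology has integer coefficients unless stated otherwise.

\section{Blocks}\label{SecBlocks}
\subsection{Two orbifolds}\label{SubsecModels}
Write $S^3$ as the union of $S^2\times[-2,2]$ and two balls $D_-,D_+$. Let $\cG\subset S^2\times\{0\}$ be either the theta graph, with $d=3$ faces, or the complete graph on four vertices, with $d=4$ faces. Call the faces $f_0,\dots,f_{d-1}$. Two distinct faces $f_i,f_j$ share exactly one edge. We give it the label $m_{ij}$, where
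\[
m_{01}=7,\qquad m_{12}=m_{23}=3,\qquad m_{ij}=2\quad\text{if }|i-j|\geq2 .
\]
Remove a small open ball around each vertex with labels $(2,3,7)$. The remaining vertices, if any, have labels $(2,3,3)$, $(2,2,7)$ and $(2,2,3)$, which are those of finite rotation groups. We thus get a compact orbifold $Q$. If $d=3$ it is the \emph{cylinder} $T\times[0,1]$. If $d=4$ its boundary is $T$ and we call it the \emph{cap}. We will use the cap with both orientations.

The complement $S^3\setminus\cG$ retracts onto the dual graph, which has one vertex in each of $D_\pm$ and one edge $\rho_i$ through each face $f_i$. With $\sigma_i=\rho_{i-1}\rho_i^{-1}$, the orbifold fundamental groups of the cylinder and of the cap are
\begin{align*}
\Delta&=\langle\sigma_1,\sigma_2\mid \sigma_1^7,\ \sigma_2^3,\ (\sigma_1\sigma_2)^2\rangle,\\
\Delta'&=\langle\sigma_1,\sigma_2,\sigma_3\mid \sigma_1^7,\ \sigma_2^3,\ \sigma_3^3,\ (\sigma_1\sigma_2)^2,\ (\sigma_2\sigma_3)^2,\ (\sigma_1\sigma_2\sigma_3)^2\rangle .
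\end{align*}
Both groups have trivial abelianization. In both cases $\sigma_1$ and $\sigma_2$ generate the group of a boundary component.

\begin{lemma}\label{LemCover}
There is a connected cover $F\to T$ of degree $n=1092$, where $F$ is a closed surface of genus $14$, that extends to a manifold cover of the cap.
\end{lemma}
\begin{proof}
Consider the following elements of $\SL_2(\F_{13})$:
\[
s_1=\begin{pmatrix}-2&1\\9&8\end{pmatrix},\qquad
s_2=\begin{pmatrix}0&-1\\1&1\end{pmatrix},\qquad
s_3=\begin{pmatrix}5&5\\1&9\end{pmatrix}.
\]
The matrices $s_2,s_3$ have trace $1$, and $s_1s_2$, $s_2s_3$, $s_1s_2s_3$ have trace $0$. The matrix $s_1$ is semisimple, and the traces of $s_1,\dots,s_1^7$ are $6,8,3,10,5,7,-2$. So $\sigma_i\mapsto s_i$ defines a homomorphism $\Delta'\to\PSL_2(\F_{13})$ that preserves the orders of the six edge rotations. It is injective on the local groups, because every element of a local group is conjugate to a power of an edge rotation. The corresponding regular cover is therefore a manifold.

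The maximal subgroups of $\PSL_2(\F_{13})$ have orders $78$, $14$ and $12$, so $s_1$ and $s_2$ generate the whole group, which has order $1092$. Hence the boundary $F$ of the cover is connected. Its Euler characteristic is $-1092/42=-26$.
\end{proof}

We write $\hat Q\to Q$ for this cover if $Q$ is the cap, and for $F\times[0,1]\to T\times[0,1]$ if $Q$ is the cylinder.

\subsection{A knotted handlebody}\label{SubsecHandlebody}
We call a compact $3$-manifold \emph{simple} if it has a hyperbolic metric with nonempty totally geodesic boundary. We use the following two theorems.

\begin{thm}[Thurston, see \cite{Morgan,Kap}]\label{ThmThurston}
Let $X$ be a compact connected irreducible $3$-manifold whose boundary is a nonempty union of $\pi_1$-injective surfaces of genus at least $2$. Suppose that $\pi_1(X)$ does not contain $\Z^2$, and that no nontrivial element of $\pi_1(X)$ preserves two distinct boundary components of the universal cover. Then $X$ is simple.
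\end{thm}

\begin{thm}[Myers {\cite[Theorem 1.1]{Myers93}}]\label{ThmMyers}
Let $X$ be a compact connected $3$-manifold, and let $K_0$ be a nonempty compact properly embedded $1$-manifold that meets every sphere of $\partial X$ in at least two points. Then $K_0$ is homotopic, relative to its boundary, to a $1$-manifold whose exterior is irreducible and $\partial$-irreducible and contains no essential annulus or torus.
\end{thm}

If such an exterior has a boundary component of genus at least $2$, then by Thurston's hyperbolization theorem it has a hyperbolic metric of finite volume with totally geodesic boundary, the tori becoming cusps.

Choose a point $p_i$ in each face $f_i$. Apply Theorem \ref{ThmMyers} to the $d$ vertical arcs above these points in $S^2\times[1,2]$, and likewise in $S^2\times[-2,-1]$. We obtain two systems of arcs with simple exteriors $E_+$ and $E_-$. Join them by the segments $\{p_i\}\times[-1,1]$, and let $V$ be the union of $D_-$, $D_+$ and thin tubes around the resulting $d$ arcs. This is a handlebody in the regular part of $Q$. Its spine is homotopic in $S^3\setminus\cG$ to the dual graph, so
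\begin{equation}\label{EqOnto}
\pi_1(V)\to\pi_1(Q)\text{ is onto.}
\end{equation}
The closure $E$ of $Q\setminus V$ decomposes as
\[
E=E_-\cup_{\Phi_-}R\cup_{\Phi_+}E_+ .
\]
Here $\Phi$ is a sphere with $d$ holes, $\Phi_\pm=\Phi\times\{\pm1\}$, and $R$ is $\Phi\times[-1,1]$ minus the balls removed in \S\ref{SubsecModels}. The orbifold $R$ is a regular neighbourhood of the union of $\partial Q$ and the singular locus. The surfaces $\Phi_\pm$ are $\pi_1$-injective in $R$, since they are already $\pi_1$-injective in its underlying space. The complement of $\Phi_\pm$ in $\partial E_\pm$ is again a sphere with $d\geq3$ holes.

\subsection{Blocks and chains}
Let $\hat E$ be the preimage of $E$ in $\hat Q$.

\begin{dfn}
A \emph{block} is an orbifold $B=E\cup_{\partial V}V_B$, where $V_B$ is a compact connected $3$-manifold with boundary $\partial V$, together with a cover $\hat V_B\to V_B$ of degree $n$ that extends the given cover of $\partial V$. We set $\hat B=\hat E\cup\hat V_B$. The block is a \emph{cap block} or a \emph{cylinder block} according to the type of $Q$.
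\end{dfn}

The space $\hat B$ is a connected manifold bounded by one or two copies of $F$. By \eqref{EqOnto}, the surface $\partial\hat V_B$ is connected. We fix a base point in $V_B$ and number its preimages from $1$ to $n$, so that the cover has a monodromy with values in the symmetric group $\mathfrak S_n$. We will modify blocks in two ways.

\begin{enumerate}
\item \emph{Connected sum.} Let $X$ be a closed connected $3$-manifold with a homomorphism $\pi_1(X)\to\mathfrak S_n$, and let $X_1,\dots,X_c$ be the components of the associated cover. Replace $V_B$ by $V_B\#X$. Then $\hat B$ is replaced by its connected sum with $X_1,\dots,X_c$ and $n-c$ copies of $S^1\times S^2$.
\item \emph{Surgery.} Let $Z\subset V_B$ be a framed link whose components have trivial monodromy. Each component has $n$ lifts, and together these form a framed link $\hat Z$. Surgery on $Z$ gives a new block, whose cover is obtained from $\hat B$ by surgery on $\hat Z$.
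\end{enumerate}

A \emph{chain} is a sequence $(B_-,B_1,\dots,B_t,B_+)$, where $B_\pm$ are cap blocks of opposite orientations and $B_1,\dots,B_t$ are cylinder blocks. Gluing consecutive blocks along $T$ gives a closed orbifold. It is covered by the \emph{manifold of the chain},
\[
\hat B_-\cup_F\hat B_1\cup_F\dots\cup_F\hat B_t\cup_F\hat B_+ .
\]

\section{Hyperbolization of blocks}\label{SecHyp}
The arguments of this section adapt those of Myers \cite{Myers82,Myers83,Myers93} to our orbifolds.

\subsection{A criterion}
\begin{prop}\label{PropHyp}
If $V_B$ is simple, then the orbifold $B$ has a hyperbolic metric with totally geodesic boundary, and $\partial\hat V_B$ is incompressible in $\hat B$.
\end{prop}
\begin{proof}
Let $\tilde B\to B$ be a finite regular cover that factors through $\hat B$. We denote preimages in $\tilde B$ by a tilde, and write $\tilde\Phi$ for the preimage of $\Phi_-\cup\Phi_+$. The components of $\tilde E_\pm$ and $\tilde V_B$ are simple. The manifold $\tilde R$ is a regular neighbourhood of the union of $\partial\tilde B$ and a graph. So each of its components is irreducible, with fundamental group the free product of a free group and of the groups of the components of $\partial\tilde B$ that it contains. The surface $\tilde\Phi$ is $\pi_1$-injective on both sides. Hence $\tilde E$ is irreducible.

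\smallskip\noindent\emph{Step 1: $\partial\tilde V_B$ is incompressible in $\tilde E$.}
Otherwise, choose a compressing disk $D$ transverse to $\tilde\Phi$ for which $D\cap\tilde\Phi$ has the least number of components. None of them is a circle, because $\tilde\Phi$ is incompressible. The pieces of $\partial\tilde V_B$ in $\tilde E_\pm$ are $\pi_1$-injective. So are its pieces in $\tilde R$, which are annuli whose cores are homotopic to curves of $\partial\tilde\Phi$. Therefore $D\cap\tilde\Phi$ is not empty.

An outermost arc $\alpha$ cuts off a subdisk $D'\subset D$ with $\partial D'=\alpha\cup\beta$ and $\beta\subset\partial\tilde V_B$. We claim that $\alpha$ is parallel in $\tilde\Phi$ to an arc of $\partial\tilde\Phi$. If $D'\subset\tilde E_\pm$, then $\partial D'$ bounds a disk in $\partial\tilde E_\pm$. This disk meets $\partial\tilde\Phi$ in a single arc, which proves the claim. If $D'\subset\tilde R$, then $\beta$ lies in one of the annuli and has both ends on the same boundary circle. So $\beta$ is homotopic into $\partial\tilde\Phi$, and the claim follows from the $\pi_1$-injectivity of $\tilde\Phi$.

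Now cut $D$ along an arc of $D\cap\tilde\Phi$ that is outermost in the disk of parallelism. This produces two disks with fewer intersections, and one of them is a compressing disk. This is a contradiction. In particular $\tilde B$ is irreducible, and $\partial\tilde B$ and $\partial\tilde V_B$ are $\pi_1$-injective in it.

\smallskip\noindent\emph{Step 2: $\tilde B$ is simple.}
Consider the Bass--Serre tree of the splitting of a component of $\tilde E$ along $\tilde\Phi$. Colour a vertex black if it comes from $\tilde E_\pm$, and white if it comes from $\tilde R$. In the hyperbolic metric of $\tilde E_\pm$, the surface $\tilde\Phi$ is isotopic to a subsurface of the boundary that is bounded by disjoint geodesics. Its lifts to the universal cover are then disjoint closed convex subsets of $\HH^3$. A nontrivial deck transformation cannot preserve two of them, since its axis would lie in both.

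It follows that a nontrivial element cannot fix two edges at a black vertex, and so fixes at most one white vertex. A subgroup isomorphic to $\Z^2$ either fixes a vertex or has a nontrivial element that fixes a line. The second case is excluded, and no vertex group contains $\Z^2$. Next, suppose that a nontrivial element preserves two lifts of components of $\partial\tilde B$. They must lie in the same lift of $\tilde R$, and they are equal because of the free product structure.

Repeat this argument for the splitting of $\tilde B$ along $\partial\tilde V_B$, with $\tilde V_B$ black and $\tilde E$ white. It shows that $\tilde B$ satisfies the hypotheses of Theorem \ref{ThmThurston}.

\smallskip\noindent\emph{Step 3.}
The double of $\tilde B$ is a closed hyperbolic manifold, on which the deck group and the reflection generate a finite group of diffeomorphisms. Every smooth action of a finite group on a closed hyperbolic $3$-manifold preserves a hyperbolic metric \cite[Theorem H]{DL}. For such a metric the fixed surface of the reflection is totally geodesic, and the metric descends to $B$.
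\end{proof}

Any two hyperbolic structures on $T$ are isotopic. So if $V_B$ is simple for every block of a chain, the metrics can be glued. The manifold of the chain is then hyperbolic, and the gluing surfaces are totally geodesic and isometric to $F$ with the metric lifted from $T$.

\subsection{Making a block hyperbolic}
\begin{prop}\label{PropMazur}
For every block $B$ there are blocks $B(m)$ of the same type, defined for all large integers $m$, with the following properties.
\begin{enumerate}
\item The manifold $V_{B(m)}$ is simple, and it contains a closed geodesic whose length tends to $0$ as $m\to\infty$.
\item The manifolds $\hat{B(m)}$ are Dehn fillings of a single compact manifold.
\item Replacing $B$ by $B(m)$ in a chain does not change the first homology of the manifold of the chain.
\end{enumerate}
\end{prop}
\begin{proof}
Take the connected sum of $V_B$ with $S^1\times S^2$, with trivial monodromy. By Theorem \ref{ThmMyers}, the circle $S^1\times\{\mathrm{pt}\}$ is homotopic to a knot $K$ whose exterior is hyperbolic with totally geodesic boundary and one cusp. The monodromy of $K$ is trivial. Fix a framing of $K$, and let $B(m)$ be the result of surgery with this framing twisted $m$ times. Then (2) holds by construction. Property (1) follows from Thurston's hyperbolic Dehn filling theorem \cite[\S5.8]{Thurston}, applied to the double of the exterior.

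Let $Y$ be the manifold of a chain containing $B$. The new manifold $Y'$ is obtained from the connected sum of $Y$ and $n$ copies of $S^1\times S^2$ by integral surgery on $n$ knots, homotopic to the $n$ circle factors. So there is a cobordism $X$ from $Y$ to $Y'$ with $n$ handles of index $1$ and $n$ handles of index $2$ that cancel algebraically. Thus $H_*(X,Y)=0$, and $H_*(X,Y')=0$ by duality. This gives (3).
\end{proof}

\section{Surgery in covers with alternating monodromy}\label{SecSurgery}
\subsection{Alternating blocks}
We say that a block $B$ is \emph{alternating} if $\pi_1(B)$ is perfect, $\pi_1(V_B)\to\pi_1(B)$ is onto, and the monodromy group is $\Alt_n$.

\begin{lemma}\label{LemPrepare}
Let $Q$ be the cap or the cylinder and let $\epsilon\in\Z/2$. There is an alternating block $B$ with $\hat B=\hat Q\#X$, where $X$ is a closed $3$-manifold such that $\dim H_1(X;\F_2)\equiv\epsilon\pmod 2$.
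\end{lemma}
\begin{proof}
The fundamental group of the Poincar\'e sphere $P$ is perfect of order $120$ and maps onto $\Alt_5$. Starting from the block $Q$, take the connected sum with $n-4$ copies of $P$, the $i$-th one acting through the alternating group of $\{i,\dots,i+4\}$. The new orbifold group is a free product of perfect groups. So it is perfect, and its monodromy group is contained in $\Alt_n$. The monodromy group contains all the cycles $(i,i+1,i+2)$, so it is $\Alt_n$. By \eqref{EqOnto}, the block is alternating.

If the parity is wrong, add one more copy of $P$, acting with one free orbit and $n-120$ fixed points. The block remains alternating. The cover of this copy has $n-119$ components, all of them homology spheres. So $X$ acquires $119$ summands $S^1\times S^2$ and no other homology.
\end{proof}

If $u$ is a based loop with trivial monodromy, we write $u^{(i)}$ for its lift starting at the $i$-th preimage of the base point.

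\begin{lemma}\label{LemGenerate}
If $B$ is alternating, then $H_1(\hat B)$ is generated by the differences $u^{(i)}-u^{(j)}$, where $u$ runs over the loops of $V_B$ with trivial monodromy.
\end{lemma}
\begin{proof}
Let $\Gamma=\pi_1(B)$, let $N$ be the kernel of the monodromy, and let $\Lambda=\pi_1(\hat B)$ be the stabilizer of $1$. Every element of $N$ is represented by a loop in $V_B$. For $\gamma\in\Gamma$ and $u\in N$, the class of $\gamma u\gamma^{-1}u^{-1}$ in $H_1(\hat B)$ has the form $u^{(i)}-u^{(1)}$. So it is enough to prove that $\Lambda/[\Gamma,N]$ is perfect.

The group $\Gamma/[\Gamma,N]$ is a perfect central extension of $\Alt_n$. Since $n\geq8$, Schur's theorem \cite{Schur} shows that it is either $\Alt_n$ or its double cover. The group $\Lambda/[\Gamma,N]$ is the preimage of $\Alt_{n-1}$. In the first case it is perfect. In the second case it is a central extension of $\Alt_{n-1}$ by $\Z/2$, and it does not split because a double transposition lifts to an element of order $4$. So it is perfect again.
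\end{proof}

Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$, and let $\Z^n_0$ be the subgroup of vectors whose coordinates have sum zero.

\begin{lemma}\label{LemRing}
For $x,y\in\Z^n_0$, the matrix $xy^{\mathsf T}$ is an integer linear combination of matrices of even permutations.
\end{lemma}
\begin{proof}
In $M_n(\Z)$ we have
\[
\bigl(1-(1\,2\,3)\bigr)\bigl(1-(3\,4\,5)\bigr)=(e_3-e_1)(e_3-e_5)^{\mathsf T}.
\]
Since $\Alt_n$ is $2$-transitive, multiplying on both sides by even permutations gives all the matrices $(e_i-e_j)(e_k-e_l)^{\mathsf T}$. The lemma follows by bilinearity.
\end{proof}

\subsection{Marked lattices}
A \emph{lattice} is a free $\Z$-module of finite rank with an integral symmetric bilinear form, which may be degenerate. A vector $\kappa$ is \emph{characteristic} if $x\cdot x\equiv\kappa\cdot x\pmod2$ for all $x$. Every lattice has one, because $x\mapsto x\cdot x$ is linear modulo $2$ and vanishes on the radical modulo $2$. The next lemma is an algebraic counterpart of the existence of even surgery presentations \cite{Kaplan}.

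\begin{lemma}\label{LemComplete}
Let $\cL$ be a lattice with Gram matrix $A$ and let $\kappa\in\cL$ be characteristic. One can add $\ell$ vectors to a basis of $\cL$ so as to obtain a unimodular lattice in which $\kappa$ is still characteristic, with
\[
\ell\equiv\dim(\coker A\otimes\F_2)\pmod 2 .
\]
\end{lemma}
\begin{proof}
Let $r$ be the rank of $\cL$. Modulo $2$, the form is an orthogonal sum of its radical, hyperbolic planes and forms $\langle1\rangle$. The number of forms $\langle1\rangle$ is congruent to $\kappa\cdot\kappa$. So the condition on $\ell$ reads $\ell\equiv r+\kappa\cdot\kappa$.

If $\kappa\in2\cL$, take the Gram matrix $\left(\begin{smallmatrix}A&I\\I&0\end{smallmatrix}\right)$, for which $\ell=r$. Otherwise, since only the class of $\kappa$ modulo $2$ matters, we may assume that $\kappa$ is the first vector of a basis $x_1,\dots,x_r$. Write $x_1\cdot x_1=1+\eta s$ with $\eta=\pm1$ and $s\geq0$. Add vectors $y_2,\dots,y_r$ and $z_1,\dots,z_s$ whose only nonzero products are
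\[
y_i\cdot x_i=1,\qquad x_1\cdot z_1=z_i\cdot z_{i+1}=1,\qquad z_1\cdot z_1=\eta,\qquad z_i\cdot z_i=2\eta\quad(i\geq2).
\]
The vector $x_1$ is still characteristic, and $\ell=r-1+s\equiv r+x_1\cdot x_1$. Expanding the determinant along the rows and columns of the $y_i$ removes them together with $x_2,\dots,x_r$. We then split off $z_1,\dots,z_s$ in turn. Each has square $\eta$ when its turn comes, and splitting it off subtracts $\eta$ from the square of $x_1$. What remains is $\langle1\rangle$, so the determinant is $\pm1$.
\end{proof}

Let $S$ be a homology sphere and let $W\subset S$ be a compact submanifold of codimension $0$. A \emph{marked lattice} is a lattice with a homomorphism $\mu$ to $H_1(W)$. It is \emph{negligible} if it is unimodular and $\mu=0$. An oriented framed link $J$ in the interior of $W$ defines a marked lattice $\cL(J)$. Its basis is the set of components, its form is given by the linking numbers and framings in $S$, and $\mu$ sends a component to its homology class. A handle slide in $W$ amounts to a change of basis of $\cL(J)$.

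Write $W_J$ for the result of surgery on $J$. Suppose that the components $J_1,\dots,J_r$ are null-homologous in $W$, and set $\cH=\Z^r\oplus H_1(W)$. For a vector $x$ of a marked lattice containing $\cL(J)$, define
\[
v(x)=\bigl((x\cdot J_i)_{1\leq i\leq r},\ \mu(x)\bigr)\in\cH .
\]
Linking numbers and inclusion identify $H_1(W\setminus J)$ with $\cH$. A knot $z$ in $W\setminus J$ then has class $v(z)$, and
\begin{equation}\label{EqHomology}
H_1(W_J)=\cH/\langle v(J_1),\dots,v(J_r)\rangle .
\end{equation}
Given $w=(w_1,\dots,w_\ell)\in\cH^\ell$ and a symmetric matrix $G\in M_\ell(\Z)$, let $\cL(w,G)$ be the marked lattice obtained from $\cL(J)$ by adding basis vectors $y_1,\dots,y_\ell$ with $v(y_j)=w_j$ and $y_i\cdot y_j=G_{ij}$.

\subsection{Realizing a lattice by a lifted link}
We keep this notation.

\begin{prop}\label{PropSimulation}
Let $B$ be an alternating block. Suppose that $\hat B$ is embedded in $W_J$, preserving orientation, and that $H_1(\hat B)\to H_1(W_J)$ is onto. Then there exist a characteristic vector $\kappa=\sum\kappa_iJ_i$ of $\cL(J)$ and a homomorphism $q:H_1(W)\to\Z/2$ with the following property. For $(a,h)\in\cH$, set
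\[
\bar q(a,h)=\sum_i\kappa_ia_i+q(h)\in\Z/2 .
\]
Let $\ell$ be even, let $w\in\cH^\ell$, and let $G\in M_\ell(\Z)$ be symmetric with $G_{jj}\equiv\bar q(w_j)\pmod 2$ for all $j$. Then there is a framed link $Z\subset V_B$, whose components have trivial monodromy, such that $\cL(J\cup\hat Z)$ is the orthogonal sum of $\cL(w,G)$ and a negligible lattice.
\end{prop}
\begin{proof}
By general position, all links and bands in $V_B$ can be chosen so that their lifts miss the cores of the surgery tori of $W_J$. We regard these lifts as lying in $W\setminus J$. Each component is joined to the base point by a path, so that its lifts are numbered. For a component $u$ with trivial monodromy and $y\in\Z^n$, we write $u(y)=\sum_iy_iu^{(i)}$.

\smallskip\noindent\emph{Step 1: the definition of $\kappa$ and $q$.}
Let $U\subset V_B$ be a framed link whose components have trivial monodromy. Call a vector of $\cL(J\cup\hat U)$ \emph{balanced} if it belongs to
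\[
\cL(J)+\sum_{u\in U}u(\Z^n_0).
\]
By Lemma \ref{LemGenerate} and \eqref{EqHomology}, we can choose $U$ so that $v$ maps the group of balanced vectors onto $\cH$. The map $x\mapsto(v(x),\,x\cdot x\bmod2)$ is a homomorphism from this group to $\cH\times\Z/2$. Its image is either the graph of a homomorphism or all of $\cH\times\Z/2$.

In the first case, write this homomorphism as $\bar q$ for some $\kappa$ and $q$. The vectors $J_i$ are balanced, so $\kappa$ is characteristic. In the second case, take any characteristic $\kappa$ and $q=0$. In both cases, every element of $\cH$ is $v(x)$ for a balanced vector $x$ with $x\cdot x\equiv\bar q(v(x))$.

\smallskip\noindent\emph{Step 2: adjusting the products.}
Let $\Omega$ be the $\ell\times\ell$ block diagonal matrix with blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We claim that, after enlarging $U$, there are balanced vectors $x_1,\dots,x_\ell$ such that
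\begin{equation}\label{EqGram}
v(x_j)=w_j,\qquad x_i\cdot x_j=G_{ij}-\Omega_{ij}.
\end{equation}
By Step 1 we can satisfy the first condition, with an error in the second that is a symmetric matrix with even diagonal. Add to $U$ a small split unknot $u$ with framing $\eta=\pm1$. Replacing each $x_j$ by $x_j+u(y_j)$, with $y_j\in\Z^n_0$, preserves $v(x_j)$ and adds $\eta\,y_i\cdot y_j$ to $x_i\cdot x_j$. Set
\[
\alpha=e_1-e_2,\qquad\beta=e_1-e_3,\qquad\text{so that}\quad \alpha\cdot\alpha=\beta\cdot\beta=2,\quad\alpha\cdot\beta=1 .
\]
Taking $y_i=\alpha$ and the other vectors zero changes one diagonal entry by $2\eta$. Taking $y_i=\alpha$, $y_j=\beta$ and the other vectors zero changes the entries $(i,j)$ and $(j,i)$ by $\eta$, and two diagonal entries by $2\eta$. Finitely many such moves remove the error.

\smallskip\noindent\emph{Step 3: handle slides.}
Add $\ell/2$ small split Hopf links $(z_1,z_2),\dots,(z_{\ell-1},z_\ell)$ in $V_B$, with framings $0$ and linking numbers $1$. Their lifts span a negligible orthogonal summand, in which $z_{2j-1}(y)\cdot z_{2j}(y')=y\cdot y'$.

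Slide $z_j$ over a component $u$ of $U$. The monodromy of $z_j$ stays trivial. In the cover this performs $n$ handle slides, which replace $z_j(y)$ by $z_j(y)\pm u(gy)$ for a permutation $g$ determined by the band. Since $\pi_1(V_B)\to\Alt_n$ is onto, every $g\in\Alt_n$ and both signs can be obtained. By Lemma \ref{LemRing}, for any $x,\gamma\in\Z^n_0$ a sequence of slides replaces $z_j(y)$ by $z_j(y)+(\gamma\cdot y)\,u(x)$.

Let $\gamma_j=\alpha$ for $j$ odd and $\gamma_j=\beta$ for $j$ even. For each $j$ and each $u$, perform these slides with $\gamma=\gamma_j$ and with $u(x)$ the component of $x_j$ along $u$. Then discard $U$, and let $Z$ be the link formed by the new components $z_j$. The lattice $\cL(J\cup\hat Z)$ is isomorphic to the sublattice of the original lattice spanned by $\cL(J)$ and the vectors
\[
z_j(y)+(\gamma_j\cdot y)\,x_j,\qquad y\in\Z^n,\quad1\leq j\leq\ell .
\]
Here we have included the component of $x_j$ in $\cL(J)$, which does not change the span.

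\smallskip\noindent\emph{Step 4: splitting the lattice.}
Since $\alpha\cdot\beta=1$, we have $\Z^n=\alpha^\perp\oplus\Z\beta=\beta^\perp\oplus\Z\alpha$. So $\cL(J\cup\hat Z)$ is the direct sum of $\cL(J)$, the span of the vectors
\[
x'_{2j-1}=z_{2j-1}(\beta)+x_{2j-1},\qquad x'_{2j}=z_{2j}(\alpha)+x_{2j},
\]
and the lattices $\mathcal N_j=z_{2j-1}(\alpha^\perp)\oplus z_{2j}(\beta^\perp)$. In the unimodular lattice $z_{2j-1}(\Z^n)\oplus z_{2j}(\Z^n)$, the sublattice $\mathcal N_j$ is the orthogonal complement of the hyperbolic plane spanned by $z_{2j-1}(\beta)$ and $z_{2j}(\alpha)$. Hence it is negligible and orthogonal to all the other terms. Finally, \eqref{EqGram} gives $v(x_j')=w_j$ and $x'_i\cdot x'_j=x_i\cdot x_j+\Omega_{ij}=G_{ij}$.
\end{proof}

\section{The homology of chains}\label{SecHomology}
\subsection{Construction of the caps}
\begin{lemma}\label{LemKill}
Let $Q$ be the cap, and let $Y=\hat Q\cup_FN$ be a closed connected $3$-manifold such that $H_1(F)\to H_1(N)$ is onto. There is a cap block $B$ such that $\hat B\cup_FN$ is a homology sphere.
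\end{lemma}
\begin{proof}
By Lemma \ref{LemPrepare}, there is an alternating block $B_0$ such that the manifold $Y_0=\hat B_0\cup_FN$ has $H_1(Y_0;\F_2)$ of even dimension. The map $H_1(\hat B_0)\to H_1(Y_0)$ is onto by the Mayer--Vietoris sequence. Write $Y_0=W_J$ for a framed link $J$ in $W=S=S^3$, and let $\kappa$ be given by Proposition \ref{PropSimulation}.

Lemma \ref{LemComplete} gives a unimodular lattice $\cL(w,G)$ with $\ell$ even. The fact that $\kappa$ remains characteristic means that $G_{jj}\equiv\bar q(w_j)$. So Proposition \ref{PropSimulation} provides a link $Z\subset V_{B_0}$ such that the linking matrix of $J\cup\hat Z$ is unimodular. Let $B$ be the result of surgery on $Z$.
\end{proof}

\begin{prop}\label{PropCaps}
There are cap blocks $B_-$ and $B_+$ such that $\hat B_-\cup_F\hat B_+$ is a homology sphere.
\end{prop}
\begin{proof}
Apply Lemma \ref{LemKill} with $N$ a handlebody, and call the resulting block $B_-$. Since $\hat B_-\cup_FN$ is a homology sphere, $H_1(F)\to H_1(\hat B_-)$ is onto. So we can apply the lemma again, with $N=\hat B_-$ and the cap of the opposite orientation.
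\end{proof}

\subsection{Construction of the cylinders}
From now on, $S$ is the homology sphere $\hat B_-\cup W\cup\hat B_+$, where $W=F\times[0,1]$. For $h\in H_1(F)$, let $\langle0\rangle_h$ be the marked lattice of rank one whose generator has square $0$ and marking $h$.

\begin{prop}\label{PropCylinders}
There is a homomorphism $q:H_1(F)\to\Z/2$ with the following property. For every $h\in\ker q$, there is a cylinder block $B_h$ such that $\hat B_h$ is obtained from $W$ by surgery on a link whose marked lattice is the orthogonal sum of $\langle0\rangle_h$ and a negligible lattice.
\end{prop}
\begin{proof}
By Lemma \ref{LemPrepare}, there is an alternating cylinder block $B$ with $\hat B=W\#X$ and $\dim H_1(X;\F_2)$ odd. Write $\hat B=W_J$, where $J$ is a surgery presentation of $X$ contained in a ball. Let $\kappa$ and $q$ be given by Proposition \ref{PropSimulation}.

By Lemma \ref{LemComplete}, we can make $\cL(J)$ unimodular by adding an odd number of vectors, keeping $\kappa$ characteristic. Give these vectors the marking $0$, so that the result is negligible. Then take the orthogonal sum with $\langle0\rangle_h$. The total number of added vectors is even, and the last one satisfies the congruence of Proposition \ref{PropSimulation} because $q(h)=0$. Surgery on the link provided by that proposition gives $B_h$.
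\end{proof}

\subsection{Realizing every abelian group}
For $x,y\in H_1(F)$, let $\theta(x,y)=\lk(x\times\{0\},y\times\{1\})$, computed in $S$. Up to sign, $\theta(x,y)-\theta(y,x)$ is the intersection form of $F$. Let $L_\pm$ be the kernel of $H_1(F)\to H_1(\hat B_\pm)$. Since $S$ is a homology sphere, $H_1(F)=L_-\oplus L_+$. We have $\theta(x,y)=0$ if $x\in L_-$ or $y\in L_+$. As the intersection form is unimodular, $\theta$ restricts to a perfect pairing $L_+\times L_-\to\Z$ between groups of rank $14$.

There exist $a\in L_+$ and $b\in L_-$ such that
\[
\theta(a,b)=1,\qquad q(a)=q(b)=0 .
\]
Indeed, $q$ vanishes on at least $2^{13}$ elements of $L_+/2L_+$. So we can choose a primitive $a\in\ker q$ such that $\theta(a,\cdot)$ and $q$ are different modulo $2$ on $L_-$. Take $b$ with $\theta(a,b)=1$. If $q(b)=1$, then $q$ does not vanish on the kernel of $\theta(a,\cdot)$ in $L_-$, and we correct $b$ by an element of this kernel.

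Set $c=a+b$. A word in the letters $a,b,c$ defines a chain: we place the corresponding blocks $B_a,B_b,B_c$, in order, between $B_-$ and $B_+$.

\begin{prop}\label{PropWord}
Let $m_1,\dots,m_s\geq0$ be integers. The manifold $Y$ of the chain defined by the word
\[
a\,c^{m_1}\,a\,c^{m_2}\cdots a\,c^{m_s}\,a\,b
\]
satisfies $H_1(Y)\simeq\Z/m_1\Z\oplus\dots\oplus\Z/m_s\Z$.
\end{prop}
\begin{proof}
The manifold $Y$ is obtained from $S$ by surgery on the links of Proposition \ref{PropCylinders}, placed at successive levels of $W$. The linking number of two curves at different levels is the value of $\theta$ on their markings. So the negligible lattices split off. If $h_i$ is the $i$-th letter of the word, then $H_1(Y)$ is the cokernel of the symmetric matrix with zero diagonal and entries $\theta(h_i,h_j)$ for $i<j$. This entry is $1$ if $h_i\in\{a,c\}$ and $h_j\in\{b,c\}$, and $0$ otherwise.

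Let $\alpha_1,\dots,\alpha_{s+1}$ be the generators attached to the letters $a$, and $\beta$ the one attached to $b$. Set $\pi_i=\alpha_1+\dots+\alpha_i$. The rows of the letters $a$ are equivalent to the relations saying that $\beta=0$ and that the generators in each subword $c^{m_i}$ have sum zero. Modulo these relations, the row of a generator $\gamma$ in the subword $c^{m_i}$ reads $\gamma=\pi_i$, and the row of $b$ reads $\pi_{s+1}=0$. We are left with the generators $\pi_1,\dots,\pi_s$ and the relations $m_i\pi_i=0$.
\end{proof}

\section{Trace fields of chains}\label{SecFields}
The proposition below is a case of the principle of Neumann and Reid \cite{NR} that the invariant trace field of an amalgam is a compositum. We include the short proof.

Realize $\Delta$ in $\PSL_2(\R)$, preserving a co-oriented plane $\Pi\subset\HH^3$. Its trace field is $\Q(\cos\frac\pi7)$. For a subfield $k\subset\C$ containing this field, the $k$-span of the lift of $\Delta$ to $\SL_2(\C)$ is a quaternion algebra $\cA_k$ over $k$ \cite[Theorem 3.2.1]{MR}. Let $\mathbf G(k)$ be the normalizer of $\cA_k$ in $\PSL_2(\C)=\PGL_2(\C)$. By the Skolem--Noether theorem, it is the image of $\cA_k^\times$.

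\begin{lemma}\label{LemFields}
Let $k$ be as above.
\begin{enumerate}
\item Let $\Gamma\supset\Delta$ be a finitely generated Kleinian group with invariant trace field $k_\Gamma$. Its invariant quaternion algebra is $\cA_{k_\Gamma}$, and $\Gamma\subset\mathbf G(k)$ if and only if $k_\Gamma\subset k$.
\item If $g\in\PSL_2(\C)$ and $g\Delta g^{-1}\subset\mathbf G(k)$, then $g\in\mathbf G(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\gamma\in\mathbf G(k)$ is represented by $x\in\cA_k^\times$, then the lifts of $\gamma^2$ to $\SL_2(\C)$ are $\pm x^2/\det x$, and they belong to $\cA_k$. Hence $\Gamma\subset\mathbf G(k)$ implies $k_\Gamma\subset k$. Since $\Delta$ is perfect, $\Delta=\Delta^{(2)}$. So in (2) the same remark gives $g\cA_kg^{-1}\subset\cA_k$, and equality holds by dimension.

The invariant quaternion algebra of $\Gamma$ contains the lift of $\Delta=\Delta^{(2)}$, so it equals $\cA_{k_\Gamma}$. It is normalized by $\Gamma$, which proves the remaining implication.
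\end{proof}

Let $B$ be a block with $V_B$ simple. Normalize its holonomy group $\Gamma_B$ so that $\Pi$ covers a boundary component and has stabilizer $\Delta$. For a cylinder block we use the lower boundary. We place a lower cap on the negative side of $\Pi$, and the other blocks on the positive side. Let $k_B$ be the invariant trace field of $\Gamma_B$.

For a cylinder block, there is an element $\tau_B\in\PSL_2(\C)$ that maps $\Pi$ to a plane covering the upper boundary, compatibly with the co-orientations and the identifications with $T$. It satisfies $\tau_B\Delta\tau_B^{-1}\subset\Gamma_B$. By Lemma \ref{LemFields},
\begin{equation}\label{EqTau}
\tau_B\in\mathbf G(k_B).
\end{equation}

\begin{prop}\label{PropField}
Let $M$ be the manifold of a chain in which $V_B$ is simple for every block $B$. Then $k(M)$ is the compositum of the fields $k_B$, and the invariant quaternion algebra of $M$ is $\cA_{k(M)}$. In particular, both depend only on the set of blocks that occur in the chain.
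\end{prop}
\begin{proof}
Let the chain be $(B_0,B_1,\dots,B_t,B_{t+1})$. Set $g_0=g_1=1$ and $g_{i+1}=g_i\tau_{B_i}$ for $1\leq i\leq t$. The holonomy group $\Gamma$ of the closed orbifold is generated by the groups $g_i\Gamma_{B_i}g_i^{-1}$, and it contains $\pi_1(M)$ with finite index.

If $k$ contains all the fields $k_{B_i}$, then $\Gamma\subset\mathbf G(k)$ by \eqref{EqTau}. Conversely, suppose that $\Gamma\subset\mathbf G(k)$. If $g_i\in\mathbf G(k)$, then $\Gamma_{B_i}\subset\mathbf G(k)$. So $k_{B_i}\subset k$, and $g_{i+1}\in\mathbf G(k)$ when $i\leq t$. By induction, $k$ contains all the fields $k_{B_i}$. We conclude with Lemma \ref{LemFields} (1).
\end{proof}

\section{Proof of Theorems \ref{ThmA} and \ref{ThmB}}\label{SecProof}
\subsection{The manifolds}
Apply Proposition \ref{PropMazur} to the five blocks $B_-,B_+,B_a,B_b,B_c$ and to the unmodified cylinder $T\times[0,1]$. For $B_+$ we keep the filling parameter $m$ as a variable. For the other five we fix it. Let $C$ be the block obtained from the unmodified cylinder. Inserting $C$ in a chain does not change the first homology, by Proposition \ref{PropMazur} (3).

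\begin{proof}[Proof of Theorem \ref{ThmB}]
Take the chain formed by the two hyperbolic caps and $j-1$ copies of $C$. Its manifold is a homology sphere by Propositions \ref{PropCaps} and \ref{PropMazur}. By Proposition \ref{PropHyp} it is hyperbolic, and the $j$ gluing surfaces are totally geodesic copies of $F$.
\end{proof}

Let $H$ be a finitely generated abelian group. Write $H=\bigoplus_{i=1}^s\Z/m_i\Z$ with $m_i\geq0$ and $m_1=1$, so that all three letters occur in the word of Proposition \ref{PropWord}. Form the chain of this word with the hyperbolic blocks, and insert $j\geq1$ consecutive copies of $C$. Its manifold $M_j(m)$ is closed and hyperbolic, and $H_1(M_j(m))\simeq H$.

The same six blocks occur for every $H$ and every $j$. So by Proposition \ref{PropField}, the invariant trace field of $M_j(m)$ is a number field $k_m\supset k_C$ that depends only on $m$, and its invariant quaternion algebra is $\cA_{k_m}$. Moreover
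\begin{equation}\label{EqVolume}
\vol M_j(m)=\vol M_1(m)+(j-1)\vol\hat C .
\end{equation}
For any fixed $m$, this already gives infinitely many manifolds with first homology $H$ and the same invariant trace field.

\subsection{Commensurability classes}
The volume of a representation $\rho:\pi_1(M)\to\PSL_2(\C)$ is the value on $\rho_*[M]$ of a fixed homomorphism $H_3(\PSL_2(\C))\to\R$, where $\PSL_2(\C)$ is viewed as a discrete group. The volume rigidity theorem of Gromov, Thurston and Goldman states that, for a closed hyperbolic $M$, it equals $\vol M$ if and only if $\rho$ is conjugate in $\PSL_2(\C)$ to the holonomy $\rho_M$ (see \cite[\S6]{Dunfield}).

For a field automorphism $\sigma$ of $\C$, let $\vol_\sigma M$ be the volume of $\sigma\circ\rho_M$. It is multiplicative under finite covers. So the ratio $\vol_\sigma M/\vol M$ is an invariant of oriented commensurability.

\begin{proof}[End of the proof of Theorem \ref{ThmA}]
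We distinguish two cases. Which one holds does not depend on $H$.

Suppose first that $k_m\neq k_C$ for some $m$. Set $k=k_m$ and $M_j=M_j(m)$, and choose $\sigma$ that is the identity on $k_C$ but not on $k$. Then $\sigma\circ\rho_{M_1}$ is not conjugate to $\rho_{M_1}$, so $\vol_\sigma M_1\neq\vol M_1$.

Let $M_C$ be the closed hyperbolic manifold obtained by identifying the two boundary components of $\hat C$. Its holonomy group lies in $\mathbf G(k_C)$ by \eqref{EqTau}. By the Skolem--Noether theorem, $\sigma$ acts on $\cA_{k_C}$, and hence on $\mathbf G(k_C)$, as a conjugation in $\PGL_2(\C)$. Therefore $\vol_\sigma M_C=\vol\hat C$.

The manifold $M_{j+1}$ is obtained by cutting $M_j$ and $M_C$ along a copy of $F$ and regluing them crosswise. The classifying maps of the two holonomies can be chosen to agree near these copies of $F$. So the class of $M_{j+1}$ in $H_3(\PSL_2(\C))$ is the sum of the classes of $M_j$ and $M_C$. Together with \eqref{EqVolume}, this gives
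\[
\frac{\vol_\sigma M_j}{\vol M_j}=\frac{\vol_\sigma M_1+(j-1)\vol\hat C}{\vol M_1+(j-1)\vol\hat C}.
\]
These numbers are pairwise distinct. A commensurability class consists of at most two oriented classes, so infinitely many of the $M_j$ are pairwise incommensurable.

Suppose now that $k_m=k_C$ for all large $m$. Set $k=k_C$ and consider the manifolds $M_1(m)$. They are Dehn fillings of one compact manifold. Since filling does not increase simplicial volume, their volumes are bounded \cite[\S6.5]{Thurston}. Each of them contains the simple manifold $\hat V_{B_+(m)}$, whose boundary is a connected incompressible surface of genus independent of $m$. These simple manifolds have infinitely many homeomorphism types, by Proposition \ref{PropMazur} (1) and Mostow rigidity. A closed hyperbolic $3$-manifold contains only finitely many incompressible surfaces of a given genus up to isotopy \cite{JO}. So there are infinitely many distinct manifolds $M_1(m)$.

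Finally, a commensurability class contains only finitely many manifolds of bounded volume. For an arithmetic class this is a theorem of Borel \cite{Borel}. For a non-arithmetic class it holds because the commensurator is a lattice, by Margulis's theorem (see \cite[\S10.3]{MR}). So infinitely many of the $M_1(m)$ are pairwise incommensurable.

In both cases the theorem holds with $\cA=\cA_k$.
\end{proof}

\end{document}
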